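# Numerical homogenization without logarithmic overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $-\operatorname{div}(A\nabla u)=f$ with an arbitrary bounded, measurable, uniformly elliptic symmetric coefficient, we construct discretizations with energy error $O(H)\|f\|_{L^2}$ and only $O(H^{-d})$ unknowns and nonzero matrix entries. Previous bounds lose a power of $\log(1/H)$. We also determine how many shape functions the worst cell needs: a bounded number if $d=2$, and $\Theta(\log\log(1/H))$ if $d\ge3$ and the contrast exceeds a fixed constant. One of the schemes uses the enrichment principle of the Extended Hybrid High-Order method.

## 1. The problem and the results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a Lipschitz polytope of diameter 1. Let $\mathcal A_\Lambda$ be the set of measurable symmetric matrix fields with $I\le A\le\Lambda I$. For $f\in L^2(\Omega)$, let $u\in H^1_0(\Omega)$ solve
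$$Lu:=-\operatorname{div}(A\nabla u)=f .$$
Let $\mathcal T$ be a conforming, shape-regular, quasi-uniform simplicial mesh with maximal diameter $H\le1/16$. Constants $c,C$ depend only on $\Omega$, $\Lambda$ and the mesh regularity. Unmarked norms are $L^2$ norms.

For the Laplacian on a convex domain, linear finite elements give
$$\|\nabla(u-u_H)\|\le CH\|f\| \tag{1}$$
with $O(H^{-d})$ unknowns and nonzero matrix entries. No linear space of this dimension gives a better order [Me]. A central question of numerical homogenization is whether general $A\in\mathcal A_\Lambda$ admit equally sparse discretizations.

### Previous results

With $\ell=\log(1/H)$, the known prices for (1) are as follows.

| Construction | Price |
|---|---|
| Localized orthogonal decomposition [MP] | $H^{-d}\ell^{d}$ nonzeros |
| AL basis [GGS]; see also [BL] | $\ell^{d+1}$ functions per node |
| Spectral generalized FEM [Ma] | $\ell^{d}$ functions per node |
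| The same, with the width bound of [HMP] (which credits an earlier proof to Jin) | $\ell^{d-1}$ functions per node |
| Super-localization [HP], with local decay proved in [HMP] | $H^{-d}\ell^{d-1}$ nonzeros, assuming a stable basis |

Hauck and Peterseim [HP] call $O(H^{-d})$ nonzeros the "tentative minimum". It was reached only under structural assumptions, such as unidirectional coefficients [BCO] or Cordes-type conditions [OZ].

Ye [Ye] proved that bounded supports and a bounded number of functions per cell cannot give uniform convergence if each function sees only boundedly many mesh layers of the coefficient. Ye leaves open the *support-only problem*: can such a basis achieve (1) if it may depend on the whole coefficient?

### New results

**Theorem 1.** For every $A\in\mathcal A_\Lambda$ and every mesh there are local enrichment spaces $Z_T$, $T\in\mathcal T$, independent of $f$, whose dimensions $n_T$ satisfy
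$$\frac1{\#\mathcal T}\sum_{T}e^{c\,n_T}\le C,\qquad \max_T n_T\le\begin{cases}C,&d=2,\\ C\log\log(1/H),&d\ge3,\end{cases} \tag{2}$$
and for which each of the following schemes satisfies (1) for all $f\in L^2(\Omega)$:

- **(a)** the extended hybrid scheme of Section 5, with the broken gradient in (1);
- **(b)** a conforming Galerkin scheme with at most $n_{T(z)}$ basis functions supported on the patch of each vertex $z$, where $T(z)$ is a cell containing $z$;
- **(c)** a stabilized version of (b), whose matrix has condition number $O(H^{-2})$.

Each scheme has $O(H^{-d})$ unknowns and $O(H^{-d})$ nonzero matrix entries.

**Theorem 2.** Let $d\ge3$. There are $\Lambda_0=\Lambda_0(d)$ and $C_*$, depending on $\Omega$ and the mesh regularity, with the following property. If $n\ge1$ and $H\le\exp(-C_*^n)$, there is a *scalar* coefficient in $\mathcal A_{\Lambda_0}$ such that, for all spaces $Y_T\subset H^1(T)$ of dimension at most $n$,
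$$\sup_{\|f\|=1}\Big(\sum_T\inf_{y\in Y_T}\|\nabla(u-y)\|_T^2\Big)^{1/2}\ge H^{1-C_*^{-n}} .$$
Hence (1), uniformly over these coefficients, forces $n\ge c\log\log(1/H)$ as $H\to0$.

Thus the tentative minimum is attained in every dimension. The support-only problem has a positive answer for $d=2$ at every contrast, and a negative answer for $d\ge3$ at contrast at least $\Lambda_0$. It has a positive answer in every dimension if the number of functions per cell is bounded on average.

These results concern the size of the coarse system. The spaces use nonlocal information about $A$, and we do not estimate the cost of computing them. One constant, in Lemma 7, comes from a compactness argument and is not explicit.

### Approach

Yemm's Extended Hybrid High-Order method [Y] treats a known singularity of the Poisson problem. It adds a finite-dimensional singular space to the local reconstruction, and adds the Neumann traces of that space to the face unknowns. The scheme is then exact on the singular space. Its error depends only on the remainder, and no inverse inequality is needed.

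In scheme (a), we apply this principle when singularities may occur everywhere and have no explicit form. The absence of inverse inequalities matters because none is available for our spaces. For all three schemes, the main task is to find a small space that leaves a remainder of size $O(H)$. We will see that it has to grow only at scales where $A$ fails to homogenize, and that a typical point has boundedly many such scales.

## 2. Universal local spaces

Extend $A$ by $I$, and $u,f$ by zero, outside $\Omega$. For $B=B(x,R)$ with $x\in\overline\Omega$, put $N_R(v)=|B|^{-1/2}\|v\|_B$ and
$$\mathcal H(x,R)=\{h\in L^2(B)\cap H^1_{\rm loc}(B):\ h=0\text{ outside }\Omega,\ Lh=0\text{ in }B\cap\Omega\}.$$
We omit $x$ when it is fixed. Caccioppoli's inequality holds for these functions, also across $\partial\Omega$, so $\mathcal H(R)$ is a Hilbert space with norm $N_R$. It equals $\{0\}$ if $R>1$. Write $\operatorname{dist}_r(v,Z)=\inf_{w\in Z}N_r(v-w)$.

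Call $Z\subset\mathcal H(x,r)$ **universal at $(x,r)$** if
$$\operatorname{dist}_r(h,Z)\le C(r/R)^{5/2}N_R(h)\qquad\text{for all }R\ge r,\ h\in\mathcal H(x,R). \tag{3}$$
One space must serve all radii $R$. Let $x_T$ be the barycenter of $T$, and let $B_T=B(x_T,4H)$.

**Lemma 3 (small remainder).** Suppose that each $Z_T$ is universal at $(x_T,4H)$. Then $u=w_T+\rho_T$ on $B_T$ with $w_T\in Z_T$, and the numbers $\varepsilon_T=H^{-1}\|\rho_T\|_{B_T}+H\|f\|_{B_T}$ satisfy
$$\sum_T\varepsilon_T^2\le CH^2\|f\|^2,\qquad \|\nabla\rho_T\|_{B(x_T,2H)}\le C\varepsilon_T. \tag{4}$$

*Proof.* Put $r=4H$ and $R_k=2^kr$. Let $u_k\in H_0^1(\Omega\cap B(x_T,R_k))$ solve $Lu_k=f$ on that set. Friedrichs' inequality gives $N_{R_k}(u_k)\le CR_k^2N_{R_k}(f)$.

We have $u_k=u$ for large $k$, and $u_{k+1}-u_k\in\mathcal H(x_T,R_k)$. Applying (3) to each difference in $u=u_0+\sum_k(u_{k+1}-u_k)$ gives
$$\operatorname{dist}_r(u,Z_T)\le CH^2\sum_{k\ge0}2^{-k/2}N_{R_k}(f).$$
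A point lies in at most $C2^{kd}$ of the balls $B(x_T,R_k)$. Hence $\sum_TH^dN_{R_k}(f)^2\le C\|f\|^2$ for each $k$, and Minkowski's inequality gives the first bound. The second is Caccioppoli's inequality for $L\rho_T=f$. ∎

The next lemma is a form of the determinant argument of Li and Wang [LW], also used in [HMP].

**Lemma 4 (one pair of radii).** There is $n_*=n_*(d,\Lambda)$ such that, for all $x,r$ and integers $k\ge1$, some $Z^{(k)}\subset\mathcal H(r)$ of dimension at most $n_*$ satisfies
$$\operatorname{dist}_r(h,Z^{(k)})\le2^{-(d+5)k}N_{2^kr}(h)\qquad\text{for all }h\in\mathcal H(2^kr).$$

*Proof.* By Caccioppoli's inequality, the restriction $\mathcal H(2R)\to\mathcal H(R)$ factors through the embedding $H^1(B_R)\subset L^2(B_R)$. After scaling, its singular values therefore satisfy $\sigma_i\le C_1i^{-1/d}$.

The product $\sigma_1\cdots\sigma_n$ is the norm of the $n$-th exterior power, so it is submultiplicative. For a composition of $k$ restrictions we obtain
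$$\sigma_n\le\big(C_1(n!)^{-1/(nd)}\big)^k.$$
Choose $n=n_*$ so that the bracket is at most $2^{-d-5}$, and truncate the singular value decomposition. ∎

**Proposition 5.** For $r\le1/4$ there is a universal space at $(x,r)$ of dimension at most $n_*(1+\log_2\log_2(1/r))$.

*Proof.* Let $Z$ be the sum of the $Z^{(k)}$ over $k=1,2,4,8,\dots$ with $2^kr\le1$. For $2r\le R\le1$, choose such a $k$ with $2^k\le R/r<2^{2k}$. Then
$$\operatorname{dist}_r(h,Z)\le2^{-(d+5)k}\,2^{kd/2}N_R(h)\le(r/R)^{5/2}N_R(h).$$
For the other $R$, the zero approximant suffices. ∎

## 3. Bounded dimension on average

We use the following standard facts about G-convergence [JKO]:

- The class $\mathcal A_\Lambda$ is sequentially compact, and G-convergence passes to subdomains.
- Weak $H^1_{\rm loc}$ limits of solutions solve the limit equation, and the fluxes converge weakly.
- Solutions with fixed Dirichlet data converge weakly in $H^1$, and their energies converge.

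### 3.1 Most cubes homogenize

For a cube $Q$, define the symmetric matrix $\mathbf a(Q)$ by
$$\xi\cdot\mathbf a(Q)\xi=\min\Big\{\frac1{|Q|}\int_QA\nabla v\cdot\nabla v:\ v-\xi\cdot x\in H_0^1(Q)\Big\}.$$
This is the usual subadditive quantity of homogenization theory; see [AKM]. It satisfies
$$\Big(\frac1{|Q|}\int_QA^{-1}\Big)^{-1}\le\mathbf a(Q)\le\frac1{|Q|}\int_QA,\qquad \mathbf a(Q)\le2^{-d}\sum_{Q'\text{ child of }Q}\mathbf a(Q'). \tag{5}$$

Let $\widehat Q$ denote the dyadic parent of $Q$, and use the Frobenius norm on matrices. For an integer $s\geq1$, call $Q$ **$s$-flat** if $|\mathbf a(Q')-\mathbf a(\widehat{Q'})|\le s^{-2}$ for all its dyadic descendants $Q'$ of generations $1,\dots,s$.

The next lemma is a quantitative differentiation statement in the sense of Cheeger [Ch].

**Lemma 6.**

1. For every $A\in\mathcal A_\Lambda$ and every cube $Q_0$, the volumes of the dyadic subcubes of $Q_0$ that are not $s$-flat sum to at most $C_s|Q_0|$, where $C_s=s^52^{sd}d\Lambda^2$.
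2. If $Q$ is $s_i$-flat for $A_i\in\mathcal A_\Lambda$ and $s_i\to\infty$, then a subsequence of $A_i$ G-converges on $Q$ to a constant matrix.

*Proof.* (1) Let $\overline{\mathbf a}$ be the average of $\mathbf a(Q')$ over the children of $Q$. Both $\mathbf a(Q)$ and $\overline{\mathbf a}-\mathbf a(Q)$ are positive semidefinite, so their Frobenius product is nonnegative. Expanding the square gives
$$\sum_{Q'}|Q'|\,|\mathbf a(Q')-\mathbf a(Q)|^2\le\sum_{Q'}|Q'|\,|\mathbf a(Q')|^2-|Q|\,|\mathbf a(Q)|^2 .$$
Summation over the dyadic tree telescopes:
$$\sum_{Q'\subsetneq Q_0}|Q'|\,|\mathbf a(Q')-\mathbf a(\widehat{Q'})|^2\le d\Lambda^2|Q_0|.$$
A non-flat $Q$ has a descendant $Q'$ with $|Q|\le2^{sd}|Q'|$ whose squared increment exceeds $s^{-4}$. Each $Q'$ serves at most $s$ ancestors. This proves (1).

(2) Let $A_\infty$ be a subsequential G-limit. For each fixed descendant $Q'$ we eventually have $|\mathbf a_i(Q')-\mathbf a_i(Q)|\le1/s_i$. Convergence of energies gives $\mathbf a_\infty(Q')=\mathbf a_\infty(Q)$. By (5) and Lebesgue differentiation, $A_\infty=\mathbf a_\infty(Q)$ almost everywhere. ∎

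Fix $2^d$ shifted dyadic grids such that every ball of radius $R$ lies in a grid cube of side at most $12R$ (the one-third trick; see [Le]). Call a ball **good** if it is contained in $\Omega$ and lies in such a cube that is $s$-flat.

### 3.2 One space serves a whole run of good scales

Let $n_0=d(d+3)/2$, the dimension of the harmonic polynomials of degree at most two. Given $M$, call $Z\subset\mathcal H(R)$ **slow** if
$$\dim Z=n_0,\qquad N_R(w)\le M^{5/2}N_{R/M}(w)\quad\text{for all }w\in Z.$$
The next proof combines the compactness method of Avellaneda and Lin [AL] with a three-ball argument in the style of L. Simon.

**Lemma 7.** There are a power of two $M\ge8$ and an integer $s$, depending only on $d,\Lambda$, such that the following hold whenever $B(x,R)$ is good.

1. $\mathcal H(R)$ contains a slow space.
2. Every slow space in $\mathcal H(R)$ restricts to a slow space in $\mathcal H(R/M)$.
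3. For every slow $Z\subset\mathcal H(R)$ and every $h\in\mathcal H(R/M)$,
$$\operatorname{dist}_{R/M^2}(h,Z)\le M^{-5/2}N_{R/M}(h).$$

*Proof.* Scale so that $x=0$ and $R=M$.

*Constant coefficients.* Let $A=\bar a$ be constant. Let $\Pi h$ be the quadratic Taylor polynomial of a solution $h$ at $0$. It lies in the $n_0$-dimensional space $\mathcal P$ of $\bar a$-harmonic polynomials of degree at most two. Interior estimates give $C_0=C_0(d,\Lambda)\ge1$ such that, for $t\le t'/2$ and $q\in\mathcal P$,
$$N_t(\Pi h)\le C_0N_t(h),\qquad N_t(h-\Pi h)\le C_0(t/t')^3N_{t'}(h),\qquad N_{t'}(q)\le C_0(t'/t)^2N_t(q).$$
Fix $M$ with $M^{1/2}\ge6C_0^2$. We show that all three conclusions hold with an extra factor $\frac12$ on the right.

For (1), take $\mathcal P$.

If $Z$ is slow and $w\in Z$, then
$$N_1(w-\Pi w)\le C_0M^{-1/2}N_1(w)\le\tfrac12N_1(w).$$
Thus $N_1(w)\le2N_1(\Pi w)$, and $\Pi:Z\to\mathcal P$ is bijective. It follows that $N_1(w)\le2C_0^2M^2N_{1/M}(w)$, which gives (2).

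For (3), choose $w\in Z$ with $\Pi w=\Pi h$. Then $N_1(w)\le2C_0N_1(h)$, so
$$N_{1/M}(h-w)\le C_0(1+2C_0)M^{-3}N_1(h)\le\tfrac12M^{-5/2}N_1(h).$$

*General coefficients.* Suppose that no $s$ works. Then one of the three assertions fails for coefficients $A_i$ with flatness parameters $s_i\to\infty$. Along a subsequence, the flat cubes containing $B_M$ converge. Apply Lemma 6(2) after mapping them to a fixed cube. Convergent similarities preserve weak convergence of gradients and fluxes, so we may assume that $A_i$ G-converges on $B_M$ to a constant $\bar a$.

The $A_i$-harmonic functions on $B_M$ with boundary data $q\in\mathcal P$ converge to $q$ in $L^2(B_M)$. They form a slow space for large $i$. So (1) cannot fail.

Now let $Z_i$ be slow spaces for $A_i$, with $N_1$-orthonormal bases. These bases are bounded in $L^2(B_M)$. By Caccioppoli and Rellich, a subsequence converges weakly in $L^2(B_M)$ and strongly in $L^2(B_1)$. The limits span a slow space $Z$ for $\bar a$.

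If (2) fails, there are $w_i\in Z_i$ with $1=N_1(w_i)>M^{5/2}N_{1/M}(w_i)$. A limit point in $Z$ contradicts the improved form of (2).

If (3) fails for $h_i$ with $N_1(h_i)=1$, a subsequence converges in $L^2(B_{1/M})$ to an $\bar a$-harmonic $h$ with $N_1(h)\le1$. The approximant $w\in Z$ constructed above is a limit of elements of $Z_i$. Hence (3) holds for large $i$, again a contradiction. ∎

Fix these $M$ and $s$.

**Proposition 8.** There are universal spaces $Z_T$ at $(x_T,4H)$ with $\sum_Te^{c\dim Z_T}\le CH^{-d}$.

*Proof.* Fix $T$. Put $R_k=4HM^k$, and let $k_*$ be the first index with $R_{k_*}>1$. Call $k\in\{1,\dots,k_*\}$ good if $B(x_T,R_{k+1})$ is good, and bad otherwise. Let $b_T$ be the number of bad indices.

*Construction.* We choose $Z_k\subset\mathcal H(R_{k-1})$ with
$$\operatorname{dist}_{R_{k-1}}(h,Z_k)\le M^{-5/2}N_{R_k}(h)\qquad\text{for all }h\in\mathcal H(R_k). \tag{6}$$
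For bad $k$, use Lemma 4. For a maximal interval $k_1\le k\le k_2$ of good indices, choose one slow space in $\mathcal H(R_{k_2+1})$. By Lemma 7(2) and (3), its restrictions satisfy (6) throughout the interval.

Let $Z_T$ be the sum of the restrictions of all $Z_k$ to $B_T$. There are at most $b_T+1$ good intervals, so
$$\dim Z_T\le n_*b_T+n_0(b_T+1).$$
Applying (6) to successive remainders proves (3) for $R=R_k$. Intermediate radii cost only a constant.

*Counting bad indices.* Fix $x\in T$, and let $\delta(x)=\operatorname{dist}(x,\partial\Omega)$. If $B(x_T,R_{k+1})\not\subset\Omega$, then $\delta(x)/2\le R_{k+1}\le M^2$. This accounts for at most $C(1+|\log\delta(x)|)$ indices.

Every other bad index gives a non-flat grid cube containing $x$, with side between $2R_{k+1}$ and $12R_{k+1}\le6$. Distinct indices give distinct cubes, because $M>6$. For a grid $\mathcal D$, let $b_{\mathcal D}(x)$ count its non-flat cubes of side at most 8 that contain $x$. Then
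$$b_T\le C(1+|\log\delta(x)|)+\sum_{\mathcal D}b_{\mathcal D}(x)\qquad(x\in T). \tag{7}$$

Let $Q_0\in\mathcal D$ have side 8. Cubes containing a common point are nested. Applying Lemma 6(1) $j$ times to chains of non-flat cubes gives
$$\int_{Q_0}b_{\mathcal D}^j\le j!\sum_{Q_0\supseteq Q_1\supseteq\dots\supseteq Q_j}|Q_j|\le j!\,C_s^j|Q_0| .$$
Hence $\int_\Omega e^{cb_{\mathcal D}}\le C$ for small $c$. Also $\int_\Omega\delta^{-1/2}\le C$. By (7) and Hölder's inequality, $\sum_T|T|e^{cb_T}\le C$ for a smaller $c$. ∎

## 4. Bounded dimension on every cell in the plane

We use a measurable-coefficient version of Bers' formal powers. The facts on quasiconformal maps used here are in [AIM].

**Lemma 9.** Let $\tilde A$ be symmetric on $\mathbb R^2$, with $K^{-1}I\le\tilde A\le KI$ and $\tilde A=I$ outside a compact set. Put $m=\lceil5K/2\rceil$. There is a space $P$ of entire solutions, with $\dim P\le2m$, such that
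$$\operatorname{dist}_r(h,P)\le C_K(r/R)^{5/2}N_R(h)$$
for every disc $B(x,R)$, every solution $h$ on it, and every $r\le R$.

*Proof.* **Step 1: interpolation.** On a disc, pair a solution $h$ with its stream function $\tilde h$, whose gradient is $\tilde A\nabla h$ rotated by $\pi/2$. The maps $F=h+i\tilde h$ are exactly the $H^1_{\rm loc}$ solutions of a real-linear Beltrami equation
$$F_{\bar z}=\mu_1F_z+\mu_2\overline{F_z},\qquad|\mu_1|+|\mu_2|\le\frac{K-1}{K+1}, \tag{8}$$
with compactly supported $\mu_1,\mu_2$. By Stoilow factorization, a nonconstant solution is a holomorphic function composed with a $K$-quasiconformal map. In particular, each of its zeros has positive local degree.

Let $\mathcal C$ be the Cauchy transform and $\mathcal S$ the Beurling transform, which is an isometry of $L^2$. For a complex polynomial $q$ of degree less than $m$, solve
$$\omega=\mu_1(q'+\mathcal S\omega)+\mu_2\overline{(q'+\mathcal S\omega)}$$
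by contraction in $L^2$. Then $F_q=q+\mathcal C\omega=q+O(1/z)$ solves (8) and depends real-linearly on $q$. For constant $q$ we have $F_q=q$.

For nonconstant $q$, factor $F_q=p\circ\chi$, where $\chi=z+O(1/z)$ is $K$-quasiconformal on $\mathbb C$. By Liouville's theorem, $p$ is a polynomial of the same degree as $q$. Thus $F_q$ has fewer than $m$ zeros whenever $q\ne0$. By counting real dimensions, the $F_q$ interpolate arbitrary complex values at any $m$ distinct points. Set $P=\{\operatorname{Re}F_q\}$.

**Step 2: stability.** Translate and scale so that $x=0$ and $R=2$. We may assume $r\le\theta$ for a small $\theta=\theta(K)$, since otherwise the zero approximant suffices. Normalize $\tilde h$ to have mean zero on $B_{3/2}$. It too solves a uniformly elliptic equation. Caccioppoli's inequality, Poincaré's inequality and local boundedness give
$$\sup_{B_1}|F|\le CN_2(h).$$
Let $G=F_q$ interpolate $F$ at $m$ distinct points of $B_r$. We claim that
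$$\sup_{B_1}|G|\le C\sup_{B_1}|F|. \tag{9}$$

This is clear if $G$ is constant. Otherwise write $G=p\circ\chi$, renormalized so that $\chi(0)=0$ and $\max_{\overline B_1}|\chi|=1$. Quasisymmetry gives $c=c(K)$ with $B_{2c}\subset\chi(B_1)$. It also gives $\chi(B_\theta)\subset B_{c/2}$ if $\theta$ is small.

Choose $t\in[c/2,c]$ at distance at least $c/(4m)$ from the moduli of all roots of $p$. For a root $a$, $|\zeta|=t$ and $|\xi|\le1$, we have $|\xi-a|\le(1+8m/c)|\zeta-a|$. With $U=\chi^{-1}(B_t)\Subset B_1$, it follows that
$$\sup_{B_1}|G|\le C\min_{\partial U}|G|.$$
If $|G|>|F|$ on $\partial U$, then $G-F$ has the same degree on $U$ as $G$, which is less than $m$. But $G-F$ has at least $m$ zeros in $U$, each of positive degree. This contradiction proves (9).

**Step 3: decay.** Unless $F=G$, write $F-G=g\circ\varphi$ on $B_1$. Here $g$ is holomorphic and $\varphi$ is a $K$-quasiconformal self-map of $B_1$ fixing $0$. Mori's theorem gives $\varphi(B_r)\subset B_\delta$ with $\delta=16r^{1/K}$, and $\delta\le\frac12$ if $\theta$ is small.

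The function $g$ has $m$ zeros in $B_\delta$. Dividing by their Blaschke product and using (9) yields
$$\sup_{B_r}|F-G|\le(3\delta)^m\sup_{B_1}|F-G|\le Cr^{5/2}N_2(h).\qquad∎$$

**Proposition 10.** If $d=2$, there is a universal space of dimension at most $C$ at every $(x,r)$.

*Proof.* *Boundary centers.* There are $r_0,b$, depending only on $\Omega$, with the following property. For each $y\in\partial\Omega$, a $b$-bi-Lipschitz map $\Phi$ of the plane sends $y$ to $0$, and $\Omega$ coincides in $B(y,r_0)$ with the preimage of the upper half-plane.

Push $A$ forward to the upper half-plane, reflect it across the axis, and set it equal to $I$ outside $B_{br_0}$. For $R\le r_0$ and $h\in\mathcal H(y,R)$, the odd extension of $h\circ\Phi^{-1}$ is a solution on $B_{R/b}$. If $R\ge b^2r$, apply Lemma 9 with radii $br$ and $R/b$. Replacing the approximant by its odd part does not increase the error.

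Now restrict the odd parts of $P$ to the upper half-plane, extend by zero, and pull back. The resulting space satisfies (3) for $b^2r\le R\le r_0$. For $R<b^2r$ use the zero approximant. For $r_0<R\le1$, first restrict to radius $r_0$. If $r\ge r_0/b^2$, the zero space is already universal.

*Interior centers.* Let $y\in\partial\Omega$ be nearest to $x$. Put $\delta=|x-y|$ and $t=\max(r,\delta)$. Then $B(x,t)\subset B(y,2t)$, and $B(y,R/2)\subset B(x,R)$ for $R\ge4t$. So a universal space $Z_1$ at $(y,2t)$ restricts to one at $(x,t)$. This settles the case $r\ge\delta$.

If $r<\delta$, take $Z_1+P$, with $P$ from Lemma 9 for $A$ itself. For $R\le\delta$, use $P$. For $R>\delta$, first approximate by $Z_1$ on $B(x,\delta)$, then approximate the remainder by $P$. The factors multiply to $C(\delta/R)^{5/2}(r/\delta)^{5/2}$. ∎

For each $T$, choose the smallest of the spaces supplied by Propositions 5, 8 and, if $d=2$, 10. Then (2) and Lemma 3 hold.

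## 5. The schemes: proof of Theorem 1

### 5.1 Neumann traces

The method of [Y] assumes Neumann traces in $L^2(F)$ on each face $F$. This can fail for rough $A$, so we use $H^{1/2}(F)$ and its dual. Set
$$\|g\|_{*,F}^2=H^{-1}\|g\|_{L^2(F)}^2+|g|_{H^{1/2}(F)}^2.$$
If $\bar v_T$ is the mean of $v\in H^1(T)$, the trace and Poincaré inequalities give
$$\|v-\bar v_T\|_{*,F}\le C\|\nabla v\|_T. \tag{10}$$

We use two known results.

- **Meyers' estimate**, up to a Lipschitz Dirichlet boundary [Mey, Gi]. There is $p>2$, which we take with $\frac12-\frac1p<\frac1d$, such that every $v\in H^1_{\rm loc}(B_T)$ vanishing outside $\Omega$ satisfies
$$H^{d/2-d/p}\|\nabla v\|_{L^p(T)}\le C\big(H^{-1}\|v\|_{B_T}+H\|Lv\|_{B_T\cap\Omega}\big).$$
- **Face-to-cell lifting** [EG, §3.1]. There is a bounded linear map $E_{TF}:W^{1/p,p'}(F)\to W^{1,p'}(T)$ such that $E_{TF}g$ has trace $g$ on $F$ and zero on the other faces. The bound is uniform after scaling $T$ to unit size.

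Note that $H^{1/2}(F)\subset W^{1/p,p'}(F)$ and $W^{1,p'}(T)\subset L^2(T)$. For $v\in W^{1,p}(T)$ with $Lv\in L^2(T)$, define
$$\langle\gamma_{TF}v,g\rangle=\int_T\big(A\nabla v\cdot\nabla E_{TF}g-(Lv)E_{TF}g\big),\qquad g\in H^{1/2}(F).$$
For $\xi\in H^1(T)$, the function $\xi-\sum_FE_{TF}(\xi|_F)$ lies in $W_0^{1,p'}(T)$. Hence
$$(A\nabla v,\nabla\xi)_T=(Lv,\xi)_T+\sum_{F\subset\partial T}\langle\gamma_{TF}v,\xi\rangle. \tag{11}$$
On a face shared by $T$ and $T'$, the two liftings glue to a test function in $W_0^{1,p'}(\Omega)$. This gives the first statement below. The second follows from Meyers' estimate and scaling:
$$\gamma_{TF}u=-\gamma_{T'F}u,\qquad|\langle\gamma_{TF}\rho_T,g\rangle|\le C\varepsilon_T\|g\|_{*,F}. \tag{12}$$

### 5.2 The extended hybrid scheme

Let $W_T=\mathbb R+Z_T|_T$. Following [Y], let $U_F\subset H^{1/2}(F)$ be spanned by the constants and the Riesz representatives of $\gamma_{TF}w$, for $w\in W_T$ and $T$ adjacent to $F$. Let $\pi_F$ be the orthogonal projection onto $U_F$.

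The unknowns are $\underline v=((v_T),(v_F))$ with $v_T\in\mathbb R$ and $v_F\in U_F$. In the global space, $v_F=0$ on boundary faces. Define $p_T\underline v\in W_T$ to have mean $v_T$ and to satisfy
$$(A\nabla p_T\underline v,\nabla w)_T=\sum_{F\subset\partial T}\langle\gamma_{TF}w,v_F\rangle\qquad\text{for all }w\in W_T.$$
Let $a_T$ be the symmetric bilinear form with
$$a_T(\underline v,\underline v)=\|A^{1/2}\nabla p_T\underline v\|_T^2+\sum_{F\subset\partial T}\|v_F-\pi_Fp_T\underline v\|_{*,F}^2 .$$
The scheme is to find $\underline u$ such that
$$\sum_Ta_T(\underline u,\underline v)=\sum_T(f,v_T)_T\quad\text{for all }\underline v,\qquad\text{and to set }u_H|_T=p_T\underline u.$$

*Stability.* Since $\pi_F$ preserves constants, (10) gives
$$\|v_F-v_T\|_{*,F}\le Ca_T(\underline v,\underline v)^{1/2}. \tag{13}$$
Together with the boundary condition, this makes the global form positive definite.

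*Exactness.* Put $I_T\xi=(\bar\xi_T,(\pi_F\xi)_F)$. The choice of $U_F$ gives $\langle\gamma_{TF}w,\pi_F\xi\rangle=\langle\gamma_{TF}w,\xi\rangle$ for $w\in W_T$. By (11), $p_TI_T$ is therefore the mean-preserving energy projection onto $W_T$. With (10), this gives
$$a_T(I_T\xi,I_T\xi)\le C\|\nabla\xi\|_T^2. \tag{14}$$
For $w\in W_T$, the stabilization vanishes on $I_Tw$. Using (11) with $\xi=1$, we obtain
$$a_T(I_Tw,\underline v)=\sum_F\langle\gamma_{TF}w,v_F-v_T\rangle .$$

*Error.* By (11), (12) and the boundary condition,
$$\sum_T(f,v_T)_T=\sum_T\sum_F\langle\gamma_{TF}u,v_F-v_T\rangle.$$
Insert $u=w_T+\rho_T$ from Lemma 3. The enrichment part cancels:
$$\sum_Ta_T(I_Tu-\underline u,\underline v)=\sum_T\Big[a_T(I_T\rho_T,\underline v)-\sum_F\langle\gamma_{TF}\rho_T,v_F-v_T\rangle\Big].$$
By (4) and (12)–(14), the right side is at most $C\sum_T\varepsilon_Ta_T(\underline v,\underline v)^{1/2}$. Taking $\underline v=(I_Tu)_T-\underline u$ gives
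$$\sum_Ta_T(\underline v,\underline v)\le CH^2\|f\|^2.$$
Finally, $u-u_H=(\rho_T-p_TI_T\rho_T)+p_T\underline v$ on $T$. This proves (a).

### 5.3 The conforming schemes

We use the partition of unity method [MB]. Let $\phi_z$ be the hat functions of all vertices, including boundary vertices, with patches $\omega_z$. For $v_z\in Z_{T(z)}|_{\omega_z}$, put
$$\mathcal R\underline v=\sum_z\phi_zv_z\in H_0^1(\Omega),\qquad\|v\|_z^2=\|\nabla v\|_{\omega_z}^2+H^{-2}\|v\|_{\omega_z}^2 .$$
For $v_z=w_{T(z)}$ we have $u-\mathcal R\underline v=\sum_z\phi_z\rho_{T(z)}$. So (4) gives
$$\|A^{1/2}\nabla(u-\mathcal R\underline v)\|^2+\sum_z\|v_z-\mathcal R\underline v\|_z^2\le CH^2\|f\|^2. \tag{15}$$
Céa's lemma on the range of $\mathcal R$ proves (b). A basis can be selected from the products $\phi_zv_z$.

For (c), solve $\mathfrak b(\underline u,\underline v)=(f,\mathcal R\underline v)$ for all $\underline v$, where $\mathfrak b$ is the symmetric form with
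$$\mathfrak b(\underline v,\underline v)=\|A^{1/2}\nabla\mathcal R\underline v\|^2+\sum_z\|v_z-\mathcal R\underline v\|_z^2 .$$
The solution minimizes the left side of (15), so $u_H=\mathcal R\underline u$ satisfies (1). Finite overlap and Friedrichs' inequality give
$$cH^2\sum_z\|v_z\|_z^2\le\mathfrak b(\underline v,\underline v)\le C\sum_z\|v_z\|_z^2.$$
In $\|\cdot\|_z$-orthonormal bases, the condition number is thus $O(H^{-2})$.

In all three schemes, only unknowns within a bounded number of mesh layers are coupled. By (2), the numbers of unknowns and of nonzeros are at most
$$C\sum_T(1+n_T)^2\le CH^{-d}.$$
This completes the proof of Theorem 1. ∎

## 6. The lower bound: proof of Theorem 2

We build a coefficient for which $m$ angular modes take turns at being the most slowly decaying one. Exchanging Fourier modes along a cylinder is familiar from the counterexamples of Pliś and Miller to unique continuation. Here we obtain an exact exchange with bounded contrast from a shear of the torus, which can be undone on a quotient sphere.

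**Lemma 11.** There is an absolute constant $C$ with the following property. Let $m\ge1$, $\tau\ge10^m$ and $r=e^{-\tau}$. On $B_1\subset\mathbb R^3$ there are a symmetric coefficient with $C^{-1}I\le A\le CI$, a measure $\mu$ with $C^{-1}dx\le d\mu\le C\,dx$, and compactly supported $u_1,\dots,u_m\in H_0^1(B_1)$, orthogonal in $L^2(B_r,\mu)$, such that
$$\|Lu_j\|\le1,\qquad\|u_j\|_{L^2(B_r,\mu)}\ge e^{-Cm}\,r^{2-10^{-m}} .$$

*Proof.* **Step 1: a sphere with a shear.** Let $S=(\mathbb R^2/\mathbb Z^2)/(\theta\sim-\theta)$, with its flat metric. This is a polyhedral sphere, so there is a bi-Lipschitz homeomorphism $\Xi:S\to\mathbb S^2$. The shear $D(\theta_1,\theta_2)=(\theta_1+\theta_2,\theta_2)$ acts on $S$ and preserves area. The functions
$$\varphi_j=2\cos2\pi(\theta_1+j\theta_2),\qquad j\in\mathbb Z,$$
are orthonormal on $S$ and satisfy $\varphi_j\circ D^{-i}=\varphi_{j-i}$. Lifting to the torus shows that $-\Delta\varphi_j=4\pi^2(1+j^2)\varphi_j$ weakly.

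Cut $S$ along the segment $\theta_2=0$. The result is a polyhedral disc whose boundary $D$ fixes pointwise. Identify it with the unit disc by a bi-Lipschitz map, and use Alexander's isotopy: for $0<t\le1$,
$$\psi_t(y)=\begin{cases}tD(y/t),&|y|\le t,\\ y,&|y|>t.\end{cases}$$
Put $\psi_0=\mathrm{id}$, and $\psi_t=D$ for $t\ge1$. The map $(t,y)\mapsto(t,\psi_t(y))$ is Lipschitz, and its inverse has the same form. It fixes the cut, so it descends to a bi-Lipschitz map of $[0,\infty)\times S$.

**Step 2: the coefficient.** For $1\le i\le m$ put $\ell_i=10^{1-i}\tau$ and $t_i=\tau-\ell_i$. Let $I_i=[t_i,t_{i+1})$ for $i<m$, and $I_m=[t_m,\infty)$. All these intervals have length greater than one. Define
$$X(t,\theta)=e^{-t}\,\Xi\big(\psi_{t-t_i}(D^{i-1}\theta)\big),\qquad t\in I_i.$$
The pieces match, so $X$ is a locally bi-Lipschitz homeomorphism of $(0,\infty)\times S$ onto $B_1\setminus\{0\}$.

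For a function $U$ on the cylinder, write $U_i(t,\cdot)=U(t,D^{-i}\cdot)$ and set
$$\mathcal E(U)=\sum_{i=1}^m\int_{I_i}e^{-t}\int_S\Big(|\partial_tU_i|^2+\frac5{64\pi^2}|\nabla_\theta U_i|^2\Big)d\theta\,dt.$$
Define $A$ by the change of variables $\int A\nabla v\cdot\nabla v=\mathcal E(v\circ X)$. Let $\mu$ be the image of $e^{-3t}d\theta\,dt$ under $X$.

In coordinates $x=e^{-t}\omega$, the Euclidean energy is $\int e^{-t}(|\partial_tv|^2+|\nabla_\omega v|^2)\,d\omega\,dt$, and $dx=e^{-3t}d\omega\,dt$. On $I_i$, put $\theta'=D^i\theta$. The change of variables becomes
$$(t,\theta')\mapsto\big(t,\Xi\psi_{t-t_i}D^{-1}\theta'\big),$$
which has an absolute bi-Lipschitz constant. This proves the bounds on $A$ and $\mu$.

**Step 3: separated solutions.** Fix $j$, and let $\lambda(t)=\frac5{16}(1+(i-j)^2)$ on $I_i$. For $Y\in W^{2,\infty}_{\rm loc}$ and compactly supported Lipschitz $V$, the bilinear form of $\mathcal E$ satisfies
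$$\mathcal E(Y\varphi_j,V)=\iint e^{-t}(-Y''+Y'+\lambda Y)\,\varphi_jV\,d\theta\,dt. \tag{16}$$
Let $a_k$ be the positive root of $a^2+a=\frac5{16}(1+k^2)$. The sequence increases, $a_0=\frac14$, and $a_k\le k$ for $k\ge1$.

Set $\alpha=a_{m-j}$ on $I_m$, and continue it backward to $t_j$ by
$$\alpha'=\alpha^2+\alpha-\lambda=(\alpha-a_{i-j})(\alpha+a_{i-j}+1)\quad\text{on }I_i .$$
Backward in time, $\alpha$ decreases toward $a_{i-j}$ without crossing it. By induction, $a_{i-j}\le\alpha\le m$ on $I_i$, and hence $\alpha\le a_{i-j}+\alpha'$. Therefore
$$\int_{t_j}^\tau\alpha\le\sum_{i\ge j}a_{i-j}\ell_i+m\le\ell_j\Big(\frac14+\sum_{k\ge1}k10^{-k}\Big)+m\le\frac38\ell_j+m. \tag{17}$$

The function $y(t)=\exp(-\int_{t_j}^t\alpha)$ solves $-y''+y'+\lambda y=0$. Let $\eta$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put $Y=\eta(t-t_j)y$, and define $u_j\circ X=Y\varphi_j$.

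This function is bounded, has finite energy, and vanishes near $\partial B_1$. The origin has zero capacity, so $u_j\in H_0^1(B_1)$ and (16) determines $Lu_j$ on all of $B_1$. The residual $g=-Y''+Y'+\lambda Y$ is supported in $[t_j,t_j+1]$ and is bounded by $Cm$. Thus
$$\|Lu_j\|^2\le C\int e^{t}g^2\,dt\le Cm^2e^{t_j}.$$
The $u_j$ are orthogonal in $L^2(B_r,\mu)$ because the $\varphi_j$ are orthogonal. Moreover,
$$\|u_j\|^2_{L^2(B_r,\mu)}=\int_\tau^\infty e^{-3t}y^2\,dt\ge\frac{e^{-3\tau}y(\tau)^2}{3+2m}.$$
Using (17) and $t_j=\tau-\ell_j$, we obtain
$$\frac{\|u_j\|_{L^2(B_r,\mu)}}{\|Lu_j\|}\ge e^{-Cm}\,e^{-2\tau+\ell_j/8}.$$
Since $\ell_j/8\ge10^{-m}\tau$, normalizing $u_j$ finishes the proof. ∎

**Proof of Theorem 2.** After a fixed translation and dilation, which affect only constants, $\Omega$ contains $B_1\times(-2,2)^{d-3}$, with $B_1\subset\mathbb R^3$. Write $x=(x',x'')$; the second variable is absent if $d=3$. Each slice $B_H\times\{x''\}$ meets at most $J$ cells, where $J$ depends only on $d$ and the mesh regularity.

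Apply Lemma 11 with $m=2J(n+1)$ and $r=H$. This is allowed if $C_*$ is large. Use the coefficient $A(x')\oplus I$ on the cylinder and $I$ elsewhere. Fix $\zeta\in C_c^\infty((-2,2)^{d-3})$ equal to one on $(-1,1)^{d-3}$, and put $v_j=u_j(x')\zeta(x'')$. Then
$$f_j:=Lv_j=\zeta Lu_j-u_j\Delta\zeta\quad\text{satisfies}\quad\|f_j\|\le C.$$

Given spaces $Y_T$, let $\mathcal Y=\bigoplus_T(Y_T+\mathbb R)\subset L^2(\Omega)$. On almost every slice, the elements of $\mathcal Y$ lie in a space of dimension at most $m/2$. By Bessel's inequality, the squared distances of $m$ orthonormal vectors from such a space sum to at least $m/2$.

Apply this in $L^2(B_H,\mu)$ and integrate over $x''\in(-1,1)^{d-3}$. For every choice of the $Y_T$,
$$\max_j\operatorname{dist}_{L^2(\Omega)}(v_j,\mathcal Y)\ge\sigma:=e^{-Cm}H^{2-10^{-m}}. \tag{18}$$

By the theorem of Marino and Spagnolo [MS], every uniformly elliptic symmetric coefficient is a G-limit of scalar coefficients. Their positive lower and upper bounds depend only on $d$ and the ellipticity constants. We can therefore choose a scalar $\kappa$ whose solutions $v_j^\kappa$, with right-hand sides $f_j$, satisfy $\|v_j^\kappa-v_j\|\le\sigma/2$ for all $j$. This choice is independent of the $Y_T$.

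By (18) and Poincaré's inequality on each cell, some $j$ satisfies
$$\Big(\sum_T\inf_{y\in Y_T}\|\nabla(v_j^\kappa-y)\|_T^2\Big)^{1/2}\ge\frac\sigma{2H}.$$
Multiply $\kappa$ by a fixed constant so that $1\le\kappa\le\Lambda_0(d)$, and normalize $f_j$. The supremum in Theorem 2 is then at least $e^{-Cm}H^{1-10^{-m}}$. Since $m\le4Jn$ and $\log(1/H)\ge C_*^n$, this exceeds $H^{1-C_*^{-n}}$ when $C_*$ is large enough. ∎
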